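\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\LL}{\mathbb L}
\newcommand{\LH}{\widehat{\mathbb L}}
\newcommand{\sh}{\widehat{\sigma}}
\newcommand{\cL}{\mathcal L}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\MSO}{\mathrm{MSO}}
\newcommand{\MSG}{\mathrm{MSG}}

\title{A Formula for the Signature Modulo $8$ \\ of \\ Poincar\'e Fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
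\maketitle

\chapter*{Lay summary}

A fibration is a space assembled from copies of one space, the fibre, indexed by the points of another, the base. Each of the three spaces has a whole number attached to it, its signature. If the assembly involves no twisting, the signature of the whole is the product of the other two. Twisting can introduce an error, which is known to be a multiple of $4$.

This paper decides when the error is a multiple of $8$. It always is, unless the dimensions of the base and the fibre both leave remainder $2$ on division by $4$. In that case the answer is given by one explicit number, equal to $0$ or $1$.

\chapter*{Abstract}

We determine the signature modulo $8$ of the total space of an arbitrary oriented Poincar\'e fibration. Part One reduces congruences over a Poincar\'e base to computations over $\zz_k$-manifolds. Part Two carries out these computations. Part Three proves the following result.

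\medskip
\noindent\textbf{Theorem \ref{main}} \textit{Let $F^d\to E^{4n}\to B^b$ be an oriented Poincar\'e fibration. If $d\not\equiv 2\pmod 4$ then, whatever the action of $\pi_1(B)$,
$$\sigma(E)-\sigma(B)\sigma(F)=0\in\zz_8.$$
If $d\equiv 2\pmod 4$ and $b=4j+2$ then
$$\sigma(E)=4\,\langle w_2(H)\,v_{2j}(B)^2,[B]\rangle\in\zz_8,$$
where $H$ is the flat bundle $H^{d/2}(F;\rr)$ over $B$ and $v_{2j}(B)$ is the Wu class.}
\medskip

The conjecture of Klaus and Teichner follows: the signature is multiplicative modulo $8$ if the action on $H^{d/2}(F;\zz_2)$ is trivial. We end with examples showing that $8$ cannot be replaced by $16$, even for actions which are trivial modulo any prescribed integer.

\tableofcontents

\setcounter{chapter}{-1}
\chapter{Introduction}

\section{The signature of a fibration: an introduction}

Let $F\to E\to B$ be a fibration of compatibly oriented Poincar\'e complexes. We study the integer
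$$\sigma(E)-\sigma(B)\sigma(F),$$
with the convention that the signature is $0$ in dimensions not divisible by $4$.

Chern, Hirzebruch and Serre \cite{CHS} showed that it vanishes when $\pi_1(B)$ acts trivially on the rational cohomology of $F$. The bundles of Kodaira \cite{Kodaira}, Atiyah \cite{Atiyah} and Hirzebruch \cite{Hirz} show that it need not vanish in general.

Divisibility by $4$ was proved by Meyer \cite{Meyer2} for surface bundles over surfaces, by Hambleton, Korzeniewski and Ranicki \cite{HKR} for bundles of $PL$ manifolds, and by Randal-Williams \cite{RW} for fibrations of Poincar\'e complexes. Divisibility by $8$ can fail \cite{Meyer2,Endo}. The following sufficient condition was proposed by Klaus and Teichner; see \cite[Introduction]{Rovi1}.

\begin{conjecture*}
If $F$ has dimension $2m$ and $\pi_1(B)$ acts trivially on $H^m(F;\zz_2)$, then $\sigma(E)-\sigma(B)\sigma(F)=0\in\zz_8$.
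\end{conjecture*}

Korzeniewski \cite{Korz} gave an argument for even $m$, in which Rovi found a gap. Rovi \cite[Theorem 6.3.1]{Rovi1}, \cite{Rovi2} proved the congruence when the action on $(H^m(F;\zz)/torsion)\otimes\zz_4$ is trivial. She also expressed the general obstruction as an Arf invariant built from the Pontryagin squares of $E$ and $B\times F$. When the base is a surface the obstruction is a second Stiefel--Whitney number, by Meyer's formula; see \cite[\S6.2]{Rovi1} and \cite{BCRR}.

We compute the obstruction in all cases.

\medskip
\noindent\textbf{Theorem \ref{main}} \textit{Let $F^d\to E^{4n}\to B^b$ be an oriented Poincar\'e fibration.
\begin{itemize}
\item[(i)] If $d\not\equiv 2\pmod 4$ then $\sigma(E)-\sigma(B)\sigma(F)=0\in\zz_8$.
\item[(ii)] If $d\equiv2\pmod 4$ and $b=4j+2$ then $\sigma(E)=4\langle w_2(H)v_{2j}(B)^2,[B]\rangle\in\zz_8$, where $H$ is the flat bundle $H^{d/2}(F;\rr)$ over $B$.
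\end{itemize}}
\medskip

So for fibres of dimension divisible by $4$, the hypothesis in Rovi's theorem and in the conjecture can be dropped altogether. For fibres of dimension $2$ modulo $4$ it can be weakened as follows.

\medskip
\noindent\textbf{Corollaries \ref{KT} and \ref{theta}} \textit{The conjecture of Klaus and Teichner holds. For $m$ odd it is enough that $\pi_1(B)$ preserve a quadratic enhancement of the form on $(H^m(F;\zz)/torsion)\otimes\zz_2$.}
\medskip

When $B$ is a closed smooth manifold, the theorem comes from a $2$-adic estimate of Meyer's index formula, one factor of $2$ beyond the estimate in \cite[\S2.3]{RW}. A Poincar\'e base presents two further difficulties.

First, the index formula has to be controlled on torsion homology classes. Here an arithmetic property of integral orthogonal representations enters. Second, the de Rham invariant contributes to the signature modulo $8$, because in the hyperquadratic $L$-theory of $\zz$ the product of the de Rham and Arf classes is $4$ \cite[Proposition 3.3]{HLN}.

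\section{Chapter outline}

\subsubsection{Part I}
Chapter \ref{background} states the results that we quote about fibrations and $L$-spectra. Chapter \ref{detect} derives a criterion for a congruence modulo $8$ to hold over a Poincar\'e base. Testing classes on $\zz_k$-manifolds is the method of Morgan and Sullivan \cite{MS}, Brumfiel and Morgan \cite{BM}, and Taylor and Williams \cite{TW}. Its use for the signature of Poincar\'e fibrations, in combination with index theory, follows Randal-Williams \cite{RW}.

\subsubsection{Part II}
Chapter \ref{twisted} computes the signature modulo $8$ of a fibration over a $\zz_k$-manifold, and Chapter \ref{derham} computes its de Rham invariant. The de Rham invariant of families is also analysed in \cite{RW}, through Grothendieck--Witt theory. We obtain the formula that we need directly from Stiefel--Whitney classes.

\subsubsection{Part III}
Chapter \ref{mult} proves Theorem \ref{main} and its corollaries. For $d\equiv0\pmod4$ we compare the fibration with a single double cover of $B$. The idea of reducing to double covers goes back to \cite{Korz}. Chapter \ref{examples} shows that the modulus $8$ is optimal.

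\part{The signature modulo $8$}

\chapter*{Introduction to Part I}

The signature modulo $8$ of the total space is the value on $[B]$ of a generalized cohomology class of $B$. We show that such a class is determined by signatures and de Rham invariants over $\zz_k$-manifolds mapping to $B$. Throughout, $\zz_k=\zz/k\zz$, the letter $k\geq2$ denotes a power of $2$, and $\zz_{(2)}$ is the localization of $\zz$ at $2$.

\chapter{Background}\label{background}

\section{$\zz_k$-manifolds}

\begin{definition}[\cite{MS}]
A \textbf{$\zz_k$-manifold} is a compact oriented smooth manifold $M$ with an identification of $\partial M$ with $k$ copies of a closed oriented manifold $\beta M$. A map from $M$ to a space is required to agree on these copies. A \textbf{$\zz_k$-Poincar\'e complex} is defined in the same way from an oriented Poincar\'e pair.
\end{definition}

The bordism groups of $\zz_k$-manifolds over $X$ are the groups $\MSO_*(X;\zz_k)$, and $\beta$ is the Bockstein. The signature $\sigma(M)$ is a bordism invariant modulo $k$. Characteristic classes are taken on the finite complex obtained by identifying the $k$ copies of $\beta M$, which has a fundamental class $[M]$ with coefficients in $\zz_k$.

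We write $M^\#$ for the closed manifold obtained by gluing the copies of $\beta M$ in pairs, and likewise for Poincar\'e complexes. The class $w_1(M^\#)$ is dual to a two-sided hypersurface, so
\begin{equation}\label{w1}
w_1(M^\#)^2=0 .
\end{equation}

We use two facts about $\MSO_{(2)}$. It is a wedge of suspensions of $H\zz_{(2)}$ and $H\zz_2$ \cite{WallCob}. By a theorem of Mahowald it receives a ring map from $H\zz_{(2)}$; see \cite[\S3]{HLN}.

\section{Poincar\'e fibrations}

Poincar\'e complexes are finitely dominated, as in \cite{WallPC}. An \textbf{oriented Poincar\'e fibration} $F^d\to E\xrightarrow{p}B^b$ has connected oriented Poincar\'e complexes as base and fibre, with $\pi_1(B)$ preserving the orientation of $F$.

The total space $E$ is then an oriented Poincar\'e complex. The Spivak fibrations of the fibres assemble to an oriented stable spherical fibration $\nu_p$ over $E$, natural under pullback, and $\nu_E\simeq p^*\nu_B\oplus\nu_p$. The collapse maps of the fibres assemble likewise \cite{Klein}. They define a class
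$$\tau(p)\in\MSG^{-d}(B),$$
where $\MSG$ is the Thom spectrum of oriented stable spherical fibrations. If $f:X\to B$ is a map from an oriented Poincar\'e complex or a $\zz_k$-manifold, then $\langle\tau(p),[X]\rangle$ is the class of $f^*E$ in $\pi_*(\MSG)$ or $\pi_*(\MSG;\zz_k)$.

For $d=2m$ we have local systems of nonsingular $(-1)^m$-symmetric forms
$$A=H^m(F;\zz)/torsion,\qquad H=A\otimes\rr .$$
If $\dim X+2m\equiv0\pmod4$, the \textbf{twisted signature} $\sigma(X;H)$ is the signature of the form on the middle cohomology of $(X,\partial X)$ with coefficients in $H$.

\begin{theorem}[{Meyer \cite{Meyer1}; see \cite[\S2.4]{RW}}]\label{meyer}
If $d$ is even then $\sigma(E)=\sigma(B;H)$. If $d$ is odd then $\sigma(E)=0$.
\end{theorem}

\section{Symmetric and hyperquadratic $L$-spectra}

Let $\LL$ and $\LH$ be the $4$-periodic symmetric and hyperquadratic (or normal) $L$-spectra of $\zz$. The group $\pi_n(\LL;\zz_k)$ is the cobordism group of $n$-dimensional symmetric Poincar\'e pairs over $\zz$ whose boundary is $k$ copies of one complex.

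\begin{theorem}[{Ranicki \cite{RanTSO}; see \cite[\S3]{HLN}, \cite[\S2]{HLWW}}]\label{ranicki}
\begin{itemize}
\item[(i)] $\pi_n(\LL)=\zz,\zz_2,0,0$ for $n\equiv0,1,2,3\pmod 4$, and $\pi_{4j}(\LH)=\zz_8$.
\item[(ii)] There are maps of homotopy ring spectra $J:\LL\to\LH$ and $\sh:\MSG\to\LH$. On $\pi_{4j}$ the map $J$ is the signature modulo $8$.
\item[(iii)] For an oriented Poincar\'e complex or $\zz_k$-Poincar\'e complex $P$, with symmetric signature $\sigma^*(P)$, we have $\sh[P]=J\sigma^*(P)$.
\end{itemize}
\end{theorem}

In particular $8$ annihilates the spectrum $\LH$. We also need the mod $2$ reduction of the formula for $\sh$ in \cite[\S1.3]{Rovi1}, which is due to Ranicki and Taylor; see also \cite{BM}.

\begin{proposition}\label{mod2}
For $z\in\pi_{4j}(\MSG)$, the mod $2$ reduction of $\sh(z)\in\zz_8$ is the characteristic number $v_{2j}^2$ of $z$.
\end{proposition}

The odd Wu classes of an oriented spherical fibration vanish. So this number is obtained by evaluating $v^2$, where $v=\Sq^{-1}(w)$ is the total Wu class.

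\chapter{Detecting congruences modulo $8$}\label{detect}

\section{The de Rham invariant of a $\zz_k$-Poincar\'e complex}

\begin{definition}
For a Poincar\'e complex $X$ of dimension $4a+1\geq5$, not necessarily orientable, put
$$\delta(X)=\langle v_{2a}\,\Sq^1v_{2a},[X]\rangle\in\zz_2 .$$
\end{definition}

For oriented $X$ this is the de Rham invariant. It is $1$ on $D\times\CP^{2a-2}$, where $D$ is the mapping torus of complex conjugation on $\CP^2$, the Dold manifold which generates $\pi_5(\MSO)$.

\begin{lemma}\label{invariants}
Let $P$ be an integral linear combination of $\zz_k$-Poincar\'e complexes of dimension $n\geq6$. Then $\sh[P]=0\in\pi_n(\LH;\zz_k)$ in each of the following cases:
\begin{itemize}
\item[(i)] $n\equiv0\pmod4$ and $\sigma(P)\equiv0\pmod{\gcd(k,8)}$;
\item[(ii)] $n\equiv1\pmod4$ and $\delta(P^\#)=0$;
\item[(iii)] $n\equiv2\pmod4$ and $\delta(\beta P)=0$;
\item[(iv)] $n\equiv3\pmod4$.
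\end{itemize}
\end{lemma}

\begin{proof}
By Theorem \ref{ranicki} it is enough to show that $\sigma^*(P)$ is divisible by $8$. The group $\pi_n(\LL;\zz_k)$ is an extension of $\mathrm{Tor}(\pi_{n-1}\LL,\zz_k)$ by $\pi_n\LL\otimes\zz_k$. In case (i) it is $\zz_k$, detected by the signature, and in case (iv) it is $0$. In case (ii) it has order $2$. In case (iii) the Bockstein identifies it with $\pi_{n-1}\LL=\zz_2$. Both remaining cases therefore follow if $P\mapsto\delta(P^\#)$ factors through $\pi_{4a+1}(\LL;\zz_k)$, since the resulting homomorphism is nonzero on $D\times\CP^{2a-2}$.

The number $\delta(P^\#)$ can be defined algebraically. Given a symmetric Poincar\'e pair over $\zz$ whose boundary is $k$ copies of one complex, glue these copies in pairs. The result is a chain complex $C$ over $\zz$ together with a symmetric Poincar\'e structure $\phi$ on $C\otimes\zz_2$. The integral complex defines the Bockstein $\Sq^1$. The Wu class $v\in H^{2a}(C;\zz_2)$ is defined by $\phi_0(v,x)=\phi_1(x,x)$ for $x\in H^{2a+1}(C;\zz_2)$. Put $\delta=\phi_0(v,\Sq^1v)$.

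A null-cobordism can be glued in the same way. Algebraic Wu classes commute with suspension \cite[\S1]{RanATS}, so the Wu class of the glued null-cobordism restricts to $v$. Hence $v$ and $\Sq^1v$ both extend over it, and $\delta=0$. Since $\delta$ is additive, it is a cobordism invariant.
\end{proof}

\section{A vanishing criterion}

Let $B$ be an oriented Poincar\'e complex. Let $z\in\MSG^{-d}(B)$ be an integral linear combination of classes $\tau(p)$ and of classes coming from $\MSO^{-d}(B)$. For a $\zz_k$-manifold $M$ over $B$, the element $\langle z,[M]\rangle$ is then represented by a combination $z_M$ of $\zz_k$-Poincar\'e complexes of dimension $\dim M+d$.

\begin{proposition}\label{criterion}
Suppose that $d\geq6$ and that, for every $k$ and every $\zz_k$-manifold $M$ over $B$,
\begin{itemize}
\item[(a)] $\sigma(z_M)\equiv0\pmod{\gcd(k,8)}$ if $\dim M+d\equiv0\pmod4$,
\item[(b)] $\delta(z_M^\#)=0$ if $\dim M+d\equiv1\pmod4$.
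\end{itemize}
Then $\sh\langle z,[B]\rangle=0$.
\end{proposition}

\begin{proof}
Put $t=\sh(z)\in\LH^{-d}(B)$. By Lemma \ref{invariants}, $t$ vanishes on $\MSO_*(B;\zz_k)$ for every $k$; in case (iii) of the lemma we apply (b) to $\beta M$. It also vanishes on $\MSO_*(B)$, because $\pi_*(\LH)$ injects into $\pi_*(\LH;\zz_8)$.

Let $R=H\zz_{(2)}$. The ring maps $R\to\MSO_{(2)}\to\LH$ make $\LH$ an $R$-module. Let $\tilde t:R\wedge B_+\to\Sigma^{-d}\LH$ be the $R$-linear extension of $t$.

The homology of $B$ is finitely generated. So there are a finite wedge $W$ of spheres and mod $2^r$ Moore spectra, and a map $g:W\to R\wedge B_+$ whose $R$-linear extension is an equivalence. Moore spectra are self-dual up to suspension. Hence the restriction of $\tilde tg$ to a wedge summand is the value of $t$ on an element of $\MSO_*(B)_{(2)}$ or of $\MSO_*(B;\zz_{2^r})$. These values are zero, so $\tilde tg=0$.

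Taking $R$-linear extensions gives $\tilde t=0$, and so $t=0$. As $\sh$ is multiplicative, $\sh\langle z,[B]\rangle=\langle t,\sh[B]\rangle=0$.
\end{proof}

\section{A cobordism class representing the first Chern class}

Let $\lambda$ be a complex line bundle over $B$, with $x=c_1(\lambda)$ and with Euler class $e\in\MSO^2(B)$. Define
$$y(\lambda)=\sum_{i\geq0}[\CP^{2i}]\,e^{2i+1}\in\MSO^2(B).$$
This is the logarithm of the formal group of oriented cobordism with its odd denominators removed. We write $\cL$ for the Hirzebruch class, associated with the series $x/\tanh x$. Both $x/\tanh x$ and $\tanh x$ have coefficients in $\zz_{(2)}$.

\begin{lemma}\label{ylemma}
\begin{itemize}
\item[(i)] For a closed oriented manifold $M^{4j+2}$ over $B$,
$$\sigma\langle y(\lambda),[M]\rangle\equiv\langle x\,\cL(M),[M]\rangle\pmod 2.$$
\item[(ii)] If $B$ is an oriented Poincar\'e complex of dimension $4j+2$,
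$$\sh\langle y(\lambda),[B]\rangle\equiv\langle x\,v_{2j}(B)^2,[B]\rangle\pmod2.$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) The submanifold dual to $e^r$ has normal bundle $r\lambda$, so its signature is $\langle(\tanh x)^r\cL(M),[M]\rangle$. Now use
$$x=\sum_{i\geq0}\frac{(\tanh x)^{2i+1}}{2i+1}\equiv\sum_{i\geq0}(\tanh x)^{2i+1}\pmod2 .$$

(ii) In the same way, the characteristic number $v^2$ of $\langle e^r,[B]\rangle$ is
$$\langle\varepsilon^r\,v(B)^2,[B]\rangle,\qquad\varepsilon=x\,v(\lambda)^{-2}.$$
Here $v(\lambda)=\Sq^{-1}(1+x)=1+x+x^2+x^4+\cdots$. So $v(\lambda)^2=1+u$ with $u=x^2+x^4+x^8+\cdots$, and $u+u^2=x^2$. Therefore, modulo $2$,
$$\sum_{i\geq0}\varepsilon^{2i+1}=\frac{\varepsilon}{1+\varepsilon^2}=\frac{x(1+u)}{1+u^2+x^2}=x .$$
The result follows from Proposition \ref{mod2} and $\sigma(\CP^{2i})=1$.
\end{proof}

\part{Fibrations over $\zz_k$-manifolds}

\chapter*{Introduction to Part II}

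We now compute the two invariants which appear in Proposition \ref{criterion}. We fix an oriented Poincar\'e fibration $F^d\to E\xrightarrow{p}B$ with $d=2m$. For a map $M\to B$ we write $E_M$ for the total space of the pullback. In this part $b$ denotes the dimension of $M$.

\chapter{The signature}\label{twisted}

\section{Reduction to the middle cohomology}

\begin{lemma}\label{relative}
For a $\zz_k$-manifold $M^b$ over $B$ with $b+d\equiv0\pmod4$,
$$\sigma(E_M)\equiv\sigma(M;H)\pmod k.$$
\end{lemma}

\begin{proof}
The real cochains of the fibres form a local system $K$ of $d$-dimensional symmetric Poincar\'e complexes over $M$. Let $U=K_{\leq m}$ be the truncation which retains the cohomology in degrees $\leq m$. There are maps
$$K\longleftarrow U\longrightarrow H[-m].$$
The complex $U\otimes U$ has cohomology in degrees $\leq d$. So the space of pairings $U\otimes U\to\rr[-d]$ is homotopy discrete, and a pairing is determined by the form it induces on $H$. The two symmetric structures pulled back to $U$ therefore agree canonically.

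The fibre $K_{<m}$ of the right-hand map is dual to the cofibre $K_{>m}$ of the left-hand map. Thus $U$ is a local system of Poincar\'e cobordisms from $K$ to $H[-m]$.

Taking cochains on $M$ gives a Poincar\'e pair whose boundary is the union of three pieces,
$$C^*(M;K)=C^*(E_M),\qquad C^*(\partial M;U),\qquad -C^*(M;H[-m]).$$
By Novikov additivity their signatures add up to $0$. The middle piece is the sum of $k$ copies of $C^*(\beta M;U)$.
\end{proof}

\section{The first Pontryagin class of an integral orthogonal system}

\begin{lemma}\label{p1}
Let $A$ be a local system of nonsingular symmetric forms over $\zz$ on a finite complex $X$, and let $H=A\otimes\rr$. Then $4p_1(H)=0\in H^4(X;\zz_{(2)})$.
\end{lemma}

\begin{proof}
Add to $A$ the constant system given by the negative of one of its fibres. Over $\zz[\frac12]$ the fibre of the sum is hyperbolic, so the monodromy lies in a split orthogonal group $O_{r,r}(\zz[\frac12])$.

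We use the commutativity of the square in \cite[Theorem A]{BK}. It says that, stably and after $2$-completion, the map
$$BO_{r,r}(\zz[\tfrac12])\to BO_{r,r}(\mathbb C)\simeq BO(2r)$$
is homotopic to reduction modulo $3$ followed by the Brauer lift. On $X$ this map classifies $H$, up to a trivial summand. The Brauer lift of a representation over $\mathbb F_3$ is fixed by the Adams operation $\psi^3$. Hence $\psi^3H-H$ has odd order in $KO^0(X)$.

Let $\gamma$ be the universal bundle over $BO(2r)$. The operation $\psi^3$ fixes real line bundles. By the splitting principle $\psi^3\gamma-\gamma$ has trivial Stiefel--Whitney classes, so it is spin. Let $\mu\in H^4(BO(2r);\zz)$ be its spin characteristic class $\frac12p_1$.

Rationally $\mu=\frac12(9-1)p_1(\gamma)=4p_1(\gamma)$, and modulo $2$ we have $\mu=w_4(\psi^3\gamma-\gamma)=0$. Thus $\mu-4p_1(\gamma)$ is a torsion class divisible by $2$. All torsion in $H^*(BO(2r);\zz)$ has order $2$, so $\mu=4p_1(\gamma)$. Since $\frac12p_1$ is additive on spin bundles, $4p_1(H)$ has odd order.
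\end{proof}

\section{The twisted signature modulo $8$}

A choice of metric reduces the structure group of $H$ to a maximal compact subgroup $G$.
\begin{itemize}
\item For $m$ even, $G=O(r_+)\times O(r_-)$ with $r_+-r_-=\sigma(F)$. We write $V=V^+\oplus V^-$ for the universal bundle and put $\xi=(V^+-V^-)\otimes\mathbb C$.
\item For $m$ odd, $G=U(g)$. We write $V$ for the universal bundle and put $\xi=\overline V-V$. We also put $\lambda=\det V$, and use the same letter for its pullback to $B$.
\end{itemize}

\begin{theorem}[\cite{Meyer1,APS,FM}]\label{index}
For $b+2m\equiv0\pmod4$, the mod $k$ index of the signature operator twisted by $\xi$ is a homomorphism $I:\MSO_b(BG;\zz_k)\to\zz_k$ with the following properties.
\begin{itemize}
\item[(i)] If $M$ is closed then $I(M)=\langle\mathrm{ch}(\psi^2\xi)\,\cL(M),[M]\rangle$.
\item[(ii)] If the $G$-bundle comes from a local system $H'$ of nonsingular $(-1)^m$-symmetric real forms, then $I(M)=\sigma(M;H')$.
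\end{itemize}
\end{theorem}

This is the form in which the index theorem is used in \cite[\S3]{RW}. In (ii), the Atiyah--Patodi--Singer index differs from $\sigma(M;H')$ by $\frac12\dim H^*(\partial M;H')$. This is a multiple of $k$, by Poincar\'e duality on the odd-dimensional manifold $\beta M$.

\begin{proposition}\label{signature}
Let $M^b$ be a $\zz_k$-manifold over $B$ with $b+2m\equiv0\pmod4$. Then modulo $\gcd(k,8)$,
$$\sigma(E_M)\equiv\begin{cases}\sigma(F)\,\sigma(M)&\text{if $m$ is even,}\\ 4\,\sigma\langle y(\lambda),[M]\rangle&\text{if $m$ is odd.}\end{cases}$$
\end{proposition}

\begin{proof}
We may assume $k=8$. Indeed for $k>8$ a $\zz_k$-manifold is a $\zz_8$-manifold, and for $k<8$ we take $8/k$ copies of $M$. Define a homomorphism $\Delta:\MSO_b(BG;\zz_8)\to\zz_8$ by
$$\Delta(M)=\begin{cases}
I(M)-\sigma(F)\sigma(M)-4\sum\limits_{a\geq0}\langle p_1(V)^{2^a}\cL(M),[M]\rangle&\text{if $m$ is even,}\\[1ex]
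I(M)-4\,\sigma\langle y(\lambda),[M]\rangle&\text{if $m$ is odd.}
\end{cases}$$
For the bundle coming from $H$, the sum over $a$ contributes nothing, by Lemma \ref{p1}. In view of Lemma \ref{relative} and Theorem \ref{index}(ii), it is therefore enough to prove that $\Delta=0$.

\medskip
\noindent\textit{Step 1: generators.} All torsion in $H_*(BG;\zz)$ has order $2$. By the splitting of $\MSO_{(2)}$, the same holds for the $2$-primary torsion of $\MSO_*(BG)$. So the Bockstein of a $\zz_8$-manifold $M$ over $BG$ is also the Bockstein of a $\zz_2$-manifold $M'$. The union $4M'$ of four copies of $M'$ is a $\zz_8$-manifold, and $M-4M'$ is bordant to a closed manifold.

Let $\Gamma\subset G$ be the diagonal subgroup $(\zz_2)^{r_++r_-}$ or $(\zz_4)^g$. The map $H_*(B\Gamma;\zz_2)\to H_*(BG;\zz_2)$ is onto. The theory $\MSO_*(-;\zz_2)$ is a sum of shifts of mod $2$ homology, so we may take $M'$ to be a $\zz_2$-manifold over $B\Gamma$. Its $G$-bundle then comes from a local system $H'$.

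\medskip
\noindent\textit{Step 2: $\Delta$ vanishes on closed manifolds.} Let $\alpha(i)$ be the number of ones in the binary expansion of $i$. Then $i!$ has $2$-adic valuation $i-\alpha(i)$.

For $m$ odd, let $s_i$ be the Newton polynomial in the Chern classes. Rationally
$$\mathrm{ch}(\psi^2\xi)=-\sum_{i\text{ odd}}\frac{2^{i+1}}{i!}\,s_i(V).$$
The coefficient has valuation $1+\alpha(i)$, which is at least $3$ for odd $i>1$. So $I(M)\equiv4\langle c_1(V)\cL(M),[M]\rangle\pmod8$, and $\Delta(M)=0$ by Lemma \ref{ylemma}(i).

For $m$ even, let $s_i$ be the Newton polynomial in the Pontryagin classes. Rationally
$$\mathrm{ch}(\psi^2\xi)=\sigma(F)+\sum_{i\geq1}\frac{2^{2i+1}}{(2i)!}\,\bigl(s_i(V)-2s_i(V^-)\bigr).$$
The coefficient again has valuation $1+\alpha(i)$. This is $2$ if $i$ is a power of $2$, and at least $3$ otherwise. Since $s_{2^a}\equiv p_1^{2^a}\pmod2$, we get $\Delta(M)=0$.

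\medskip
\noindent\textit{Step 3: $\Delta$ vanishes on $4M'$.} The terms of $\Delta$ with an explicit factor $4$ vanish on $4M'$. It remains to show that $\sigma(M';H')\equiv\sigma(F)\sigma(M')\pmod2$.

Put $c=b/2$. Modulo $2$, the signature $\sigma(M';H')$ is the dimension of the image of $H^c(M',\partial M';H')\to H^c(M';H')$. By the long exact sequence of the pair, this dimension is congruent to
$$\sum_{i\leq c}\dim H^i(M',\partial M';H')+\sum_{i<c}\dim H^i(M';H')+\sum_{i<c}\dim H^i(\partial M';H').$$
The last sum is even, as $\partial M'$ consists of two copies of $\beta M'$. By duality the first two sums together are congruent to $\mathrm{rank}(H')\chi(M')$. So
$$\sigma(M';H')\equiv\mathrm{rank}(H')\,\chi(M')\pmod2 .$$
For $m$ odd the rank is even. For $m$ even the rank is congruent to $\sigma(F)$, and the same formula with constant coefficients gives $\chi(M')\equiv\sigma(M')$.
\end{proof}

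\chapter{The de Rham invariant}\label{derham}

All cohomology in this chapter has coefficients in $\zz_2$, and $d\geq6$ is even.

\section{Vertical Stiefel--Whitney classes}

Write $w(p)=w(\nu_p)^{-1}=1+\omega_2+\omega_3+\cdots\in H^*(E)$. There is no term $\omega_1$, since the fibration is oriented. Let $p_!:H^*(E)\to H^{*-d}(B)$ be integration along the fibre. The Wu formula on $F$ gives $p_!(\omega_d)=\chi(F)$.

\begin{definition}
The \textbf{de Rham class} of the fibration is
$$\theta(p)=p_!(\omega_2\,\omega_{d-1})\in H^1(B).$$
\end{definition}

These classes are natural under pullback. For a map $g:X\to Y$ of Poincar\'e complexes, the definition of the Wu classes gives the Riemann--Roch formula
\begin{equation}\label{RR}
\Sq(g_!x)=g_!\bigl(\Sq(x)\,w(X)^{-1}g^*w(Y)\bigr).
\end{equation}

\begin{lemma}\label{vertical}
Over any closed manifold $N$ mapping to $B$,
\begin{itemize}
\item[(i)] $\omega_i=0$ for $i>d$,
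\item[(ii)] $p_!(\omega_2\,\omega_d)=\theta(p)^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The projection $pr_1:E_N\times_NE_N\to E_N$ is a pullback of $p$, so
$$w(E_N\times_NE_N)=pr_1^*w(E_N)\,pr_2^*w(p).$$
For the diagonal map $g:E_N\to E_N\times_NE_N$, formula \eqref{RR} gives $\Sq(g_!1)=g_!w(p)$. The class $g_!1$ has degree $d$, so $g_!\omega_i=0$ for $i>d$. Finally $g_!$ is injective, being split by $(pr_1)_!$.

(ii) Put $x=\omega_{d-2}$. By (i), $\omega_1=0$ and the evenness of $d$, Wu's formula for the Steenrod squares of Stiefel--Whitney classes gives
$$\Sq^1x=\omega_{d-1},\qquad\Sq^2x=\omega_2x+\tbinom{d-3}{2}\omega_d,\qquad\Sq^4x=\omega_4x+\tbinom{d-5}{2}\omega_2\omega_d .$$
We have $p_!x=0$ for reasons of degree, and $w(p)^{-1}=1+\omega_2+\omega_3+(\omega_4+\omega_2^2)+\cdots$. The degree $2$ part of \eqref{RR} for the projection is therefore
\begin{align*}
0&=p_!\bigl(\Sq^4x+\omega_2\Sq^2x+\omega_3\Sq^1x+(\omega_4+\omega_2^2)x\bigr)\\
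&=p_!(\omega_2\omega_d+\omega_3\omega_{d-1}),
\end{align*}
since $\binom{d-3}{2}+\binom{d-5}{2}$ is odd. On the other hand $\Sq^1$ commutes with $p_!$, and $\Sq^1\omega_{d-1}=0$. Hence
$$\theta(p)^2=\Sq^1\theta(p)=p_!(\omega_3\omega_{d-1}).\qedhere$$
\end{proof}

\section{The de Rham invariant of the total space}

\begin{proposition}\label{dR}
Let $M^b$ be a $\zz_k$-manifold over $B$ with $b+d\equiv1\pmod4$. Write $N=M^\#$, $w_i=w_i(N)$ and $\theta=\theta(p)$. Then
$$\delta(E_N)=\chi(F)\,\langle w_2w_{b-2},[N]\rangle+\langle w_{b-1}\theta+w_{b-2}\theta^2,[N]\rangle .$$
If $d\equiv2\pmod4$ then $\delta(E_N)=0$.
\end{proposition}

\begin{proof}
Let $X=E_N$, of dimension $4a+1$. Since $w=\Sq(v)$ and $v_i(X)=0$ for $i>2a$, we have $w_{4a-1}(X)=\Sq^{2a-1}v_{2a}$. The Adem relation
$$\Sq^2\Sq^{2a-1}=\Sq^{2a}\Sq^1+\tbinom{2a-2}{2}\Sq^{2a+1}$$
now gives
$$v_2(X)\,w_{4a-1}(X)=\Sq^2\Sq^{2a-1}v_{2a}=\Sq^{2a}\Sq^1v_{2a}=v_{2a}\Sq^1v_{2a}.$$
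We have $w(X)=p^*w(N)\,w(p)$. By \eqref{w1}, $v_2(X)=w_2+\omega_2$. By Lemma \ref{vertical}(i),
$$w_{4a-1}(X)=w_b\,\omega_{d-2}+w_{b-1}\,\omega_{d-1}+w_{b-2}\,\omega_d .$$
Here $w_b=0$ because $b$ is odd, and $w_2w_{b-1}=0$ for reasons of degree. Multiply by $v_2(X)$, integrate along the fibre and apply Lemma \ref{vertical}(ii). This gives the formula.

Suppose now that $d\equiv2\pmod4$. Then $\chi(F)$ is even and $b=4j+3$. Write $v_i=v_i(N)$. For $x\in H^{2j+2}(N)$, equation \eqref{w1} gives
$$v_{2j+1}x=\Sq^1\Sq^{2j}x=w_1\Sq^{2j}x=\Sq^{2j}(w_1x)=v_{2j}w_1x .$$
So $v_{2j+1}=w_1v_{2j}$, and
$$w_{b-1}=v_{2j+1}^2=0,\qquad w_{b-2}=\Sq^{2j}v_{2j+1}=w_1v_{2j}^2 .$$
Finally $w_1v_{2j}^2\theta^2=\Sq^1\bigl((v_{2j}\theta)^2\bigr)=0$. Thus every term of the formula vanishes.
\end{proof}

\part{The signature of a fibration modulo $8$}

\chapter*{Introduction to Part III}

By Part II, the invariants of a fibration over $\zz_k$-manifolds depend only on $\sigma(F)$ and $\theta(p)$ when $d\equiv0\pmod4$, and only on $c_1(H)$ when $d\equiv2\pmod4$. In each case we choose a model with the same invariants whose value on $[B]$ can be computed. Proposition \ref{criterion} then gives the main theorem.

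\chapter{Multiplicativity of the signature modulo $8$}\label{mult}

\section{Double covers}

For $\theta\in H^1(B;\zz_2)$ let $\widetilde B\to B$ be the corresponding double cover, with covering transformation $T$. Let $\rr_\theta$ be the associated local system of rank one, with its positive definite form. The next lemma is known \cite{Weiss,RanBook}. We include a proof, which uses the form of Browder and Livesay \cite{BL}.

\begin{lemma}\label{double}
For an oriented Poincar\'e complex $B^{4j}$, $\sigma(B;\rr_\theta)=\sigma(B)\in\zz_8$.
\end{lemma}

\begin{proof}
Consider the nonsingular symmetric form $(x,x')\mapsto\langle x\cup Tx',[\widetilde B]\rangle$ on $H^{2j}(\widetilde B;\zz)/torsion$. Splitting the real cohomology into the eigenspaces of $T$ shows that its signature is $\sigma(B)-\sigma(B;\rr_\theta)$.

Let $K=K(\zz_2,2j)$, with fundamental class $\iota$. The map $(x,Tx):\widetilde B\to K\times K$ is equivariant. The class $\iota\times\iota$ extends over the homotopy orbit space of $K\times K$, as Steenrod's external square. So the mod $2$ reduction of $x\cup Tx$ is pulled back from $B$, and it vanishes on $[\widetilde B]$. The form is therefore even, and its signature is divisible by $8$.
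\end{proof}

Let $T$ act on $\CP^2$ by complex conjugation, and put
$$E_\theta=(\widetilde B\times\CP^2)/T .$$
This is an oriented fibration over $B$ with middle cohomology $\rr_\theta$. So $\sigma(E_\theta)=\sigma(B;\rr_\theta)$, by Theorem \ref{meyer}.

\section{The formula for the signature}

\begin{theorem}\label{main}
Let $F^d\to E^{4n}\xrightarrow{p}B^b$ be an oriented Poincar\'e fibration.
\begin{itemize}
\item[(i)] If $d\not\equiv2\pmod4$ then
$$\sigma(E)-\sigma(B)\sigma(F)=0\in\zz_8 .$$
\item[(ii)] If $d\equiv2\pmod4$ and $b=4j+2$ then
$$\sigma(E)=4\,\langle w_2(H)\,v_{2j}(B)^2,[B]\rangle\in\zz_8 .$$
\end{itemize}
\end{theorem}

\begin{proof}
For odd $d$ this is Theorem \ref{meyer}, so let $d$ be even. Replace $E$ by $E\times\CP^4$, keeping $H$ and $\lambda$ for the bundles of the original fibration. None of the signatures $\sigma(E)$, $\sigma(F)$, $\sigma(E_M)$ changes, so the conclusion of Proposition \ref{signature} is unaffected. Writing $d$ for the new fibre dimension, we have $d\geq8$.

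(i) Let $d\equiv0\pmod4$ and $\theta=\theta(p)$. Consider the fibrations
$$p':E_\theta\times\CP^{d/2-2}\to B,\qquad p'':B\times\CP^{d/2}\to B .$$
Their fibres have dimension $d$, signature $1$ and odd Euler characteristic, and $\theta(p'')=0$.

We claim that $\theta(p')=\theta$. By Proposition \ref{dR} with $M=S^1$, the value of $\theta(p')$ on a loop is the de Rham invariant of the total space over that loop. This total space is $D\times\CP^{d/2-2}$ if $\theta$ is nonzero on the loop, and $S^1\times\CP^2\times\CP^{d/2-2}$ otherwise. The claim follows.

Now put
$$z=\tau(p)-\tau(p')-(\sigma(F)-1)\,\tau(p'')\in\MSG^{-d}(B).$$
Condition (a) of Proposition \ref{criterion} holds by Proposition \ref{signature}, applied to each of the three fibrations. Condition (b) holds by Proposition \ref{dR}: the terms containing $\theta$ cancel, and the remaining term has the even coefficient $\chi(F)-1-(\sigma(F)-1)$. Hence
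$$\sigma(E)-\sigma(B;\rr_\theta)-(\sigma(F)-1)\,\sigma(B)=0\in\zz_8 ,$$
and Lemma \ref{double} completes the proof of (i).

(ii) Let $d\equiv2\pmod4$, and put
$$z=\tau(p)-4\,[\CP^{d/2+1}]\,y(\lambda)\in\MSG^{-d}(B).$$
Condition (a) holds by Proposition \ref{signature}. Condition (b) holds by the last statement of Proposition \ref{dR}, since $\delta$ vanishes on multiples of $4$. Hence
$$\sigma(E)=4\,\sh\langle y(\lambda),[B]\rangle\in\zz_8 .$$
The class $c_1(\lambda)$ reduces to $w_2(H)$ modulo $2$, so Lemma \ref{ylemma}(ii) gives the formula.
\end{proof}

\begin{remark}
The theorem evaluates the Arf invariant of \cite[Theorem 6.2.1]{Rovi1}. It is $0$ when base and fibre have dimensions divisible by $4$, and $\langle w_2(H)v_{2j}(B)^2,[B]\rangle$ otherwise.
\end{remark}

\begin{remark}
Chapter \ref{derham} uses the fibration itself, and not only its monodromy. We make no claim about an abstract local system of forms over a Poincar\'e complex.
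\end{remark}

\section{Multiplicativity modulo $8$ in the $\zz_2$-trivial case}

\begin{corollary}\label{KT}
Let $F^{2m}\to E^{4n}\to B$ be an oriented Poincar\'e fibration. If $\pi_1(B)$ acts trivially on $(H^m(F;\zz)/torsion)\otimes\zz_2$, in particular if it acts trivially on $H^m(F;\zz_2)$, then
$$\sigma(E)-\sigma(B)\sigma(F)=0\in\zz_8 .$$
\end{corollary}

\begin{proof}
The module $A\otimes\zz_2$ is a subquotient of $H^m(F;\zz_2)$, so the second hypothesis implies the first. For $m$ even we apply Theorem \ref{main}(i).

For $m$ odd and $\dim B=4j+2$ there is an elementary argument. Choose a symplectic basis $e_i,f_i$ of the constant system $A\otimes\zz_2$. A class $x=\sum(x_ie_i+x'_if_i)\in H^{2j+1}(B;A\otimes\zz_2)$ has square $\sum(x_ix'_i+x'_ix_i)=0$. So the nonsingular form on $H^{2j+1}(B;A)/torsion$ is even. Its signature, which is $\sigma(E)$, is divisible by $8$.
\end{proof}

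For $m$ odd the formula gives more.

\begin{corollary}\label{theta}
If $m$ is odd and $\pi_1(B)$ preserves a quadratic enhancement $h:A\otimes\zz_2\to\zz_2$ of the intersection form, then $\sigma(E)=0\in\zz_8$.
\end{corollary}

\begin{proof}
Adding a constant summand to $A$ does not change $c_1(H)$. So we may assume that $h$ has Arf invariant $0$ and that the monodromy lies in the theta subgroup $\Sp^q_{2g}(\zz)$, with $g$ large.

This group has abelianization $\zz_4$ \cite{JM}, and the signature $\pm4c_1$ is divisible by $8$ on its second homology \cite{GRW}; both facts are recalled in \cite{KRW}. By universal coefficients $c_1(H)=2x+t$, where $x,t\in H^2(B;\zz)$ and $4t=0$.

The class $v_{2j}(B)^2$ is the reduction of a class $\ell\in H^{4j}(B;\zz_8)$ \cite{BM}. The element $\langle t\,\ell,[B]\rangle\in\zz_8$ is annihilated by $4$, so it is even. Hence $\langle w_2(H)v_{2j}(B)^2,[B]\rangle=0$, and Theorem \ref{main}(ii) applies.
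\end{proof}

\chapter{Examples with non-multiplicative signature}\label{examples}

Multiplying the base or the fibre of a fibration by $\CP^2$ does not change $\sigma(E)-\sigma(B)\sigma(F)$. So each example below persists when $b$ or $d$ is increased by a multiple of $4$.

\section{The known examples}

\begin{example}
Endo \cite{Endo} constructed a surface bundle over a surface with signature $-4$. So the right-hand side of Theorem \ref{main}(ii) is nonzero for some smooth bundle in every pair of dimensions $b\equiv d\equiv2\pmod4$.
\end{example}

\begin{example}
The modulus in Theorem \ref{main}(i) is optimal, by a variant of Wall's examples of non-multiplicative coverings \cite{WallPC}.

The signatures at the two characters of $\zz_2$ identify $L_8(\zz[\zz_2])$ with $8\zz\oplus8\zz$ \cite[\S13A]{WallBook}. Realize the element $(8,0)$ by a normal cobordism from the identity of $\mathbb{RP}^7$ to a homotopy equivalence. Glue the two ends by this homotopy equivalence. The result is an oriented Poincar\'e complex $B^8$, with a class $\theta$ pulled back from $\mathbb{RP}^7$, such that $\sigma(B)=8$ and $\sigma(B;\rr_\theta)=0$. The fibration $\CP^2\to E_\theta\to B$ has
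$$\sigma(E_\theta)-\sigma(B)\sigma(\CP^2)=-8 .$$
Its monodromy is trivial on $H^*(\CP^2;\zz_2)$.
\end{example}

\section{Constructing further examples}

One might expect a deeper congruence condition on the monodromy to give a higher power of $2$. It does not. The proof uses a theorem of Deligne, in the spirit of \cite{KRW}.

\begin{proposition}
For every $q\geq1$ there is an oriented Poincar\'e fibration $F^6\to E^8\to B^2$ such that $\pi_1(B)$ acts trivially on $H^*(F;\zz/q\zz)$ and $\sigma(E)\equiv8\pmod{16}$.
\end{proposition}

\begin{proof}
Let $F$ be the connected sum of $g\geq3$ copies of $S^3\times S^3$. Let $\mathcal G$ be the group of homotopy classes of its orientation-preserving self-equivalences. The homomorphism $\mathcal G\to\Sp_{2g}(\zz)$ is onto \cite{Kreck}.

Its kernel is finite. Indeed an element of the kernel is homotopic to the identity on the $3$-skeleton, and so differs from the identity by an element of $\pi_6(F)$. This group is finite, since the rational homotopy Lie algebra of $F$ is generated by $\pi_3$.

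The group $\mathcal G$ is residually finite \cite{Sullivan,Mezher}. So there is a finite-index subgroup $\Gamma\subset\Sp_{2g}(\zz)$ which lifts to $\mathcal G$ and consists of matrices congruent to $1$ modulo $2q$.

Let $\widetilde{\Sp}$ be the central extension of $\Sp_{2g}(\zz)$ by $\zz$ classified by $c_1$. Deligne \cite{Deligne} proved that every finite-index subgroup of $\widetilde{\Sp}$ contains $2\zz$.

Suppose that $c_1$ is divisible by $4$ on $H_2(\Gamma)$. Then its reduction modulo $4$ lies in $\mathrm{Ext}(H_1(\Gamma),\zz_4)$, so it vanishes on the commutator subgroup of $\Gamma$. That subgroup has finite index, by Kazhdan's property (T). A splitting of $\widetilde{\Sp}/4\zz$ over it gives a finite-index subgroup of $\widetilde{\Sp}$ which meets $\zz$ in $4\zz$. This contradicts Deligne's theorem.

There is therefore a closed connected oriented surface $B$ and a homomorphism $\pi_1(B)\to\Gamma$ with $\langle c_1,[B]\rangle\not\equiv0\pmod4$. Since $B$ is $2$-dimensional, the lift $\pi_1(B)\to\mathcal G$ is the monodromy of a fibration with fibre $F$. By Meyer's formula
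$$\sigma(E)=\pm4\langle c_1,[B]\rangle\not\equiv0\pmod{16},$$
while $\sigma(E)\equiv0\pmod8$ by Corollary \ref{KT}.
\end{proof}

The last two constructions give Poincar\'e fibrations. We do not assert that they are realized by smooth bundles.

\end{document}
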